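# Fixed points of ℓ₁-contractions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:[0,1]^d\to[0,1]^d$ be nonexpansive in the $\ell_1$ norm and given as a black box. We find a point $x$ with $\|f(x)-x\|_1\le\varepsilon$ in deterministic time polynomial in $d$ and $\log(1/\varepsilon)$. Polynomially many queries were known to suffice, but no polynomial-time algorithm was known. The proof includes an accounting of positive and negative parts resembling one that Ghosh used to analyse best-response dynamics in Tullock contests. We use this accounting to steer a random walk, and we turn the walk's final distribution into information about the fixed point.

## 1. Introduction

Throughout, $\|\cdot\|$ is the $\ell_1$ norm. A map $f:[0,1]^d\to[0,1]^d$ is *nonexpansive* if $\|f(x)-f(y)\|\le\|x-y\|$ for all $x,y$. It is a *$\lambda$-contraction*, for $\lambda<1$, if $\|f(x)-f(y)\|\le\lambda\|x-y\|$ for all $x,y$.

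We access $f$ through an oracle. Given a rational point $x$ and a rational $\delta>0$, it returns a rational vector of polynomial bit length within distance $\delta$ of $f(x)$.

**Theorem 1.** There is a deterministic algorithm that, given $\varepsilon\in(0,1]$ and an oracle for an $\ell_1$-nonexpansive map $f:[0,1]^d\to[0,1]^d$, returns a point $x$ with $\|f(x)-x\|\le\varepsilon$. It makes $O(d^9\log^5(2d/\varepsilon))$ queries, each with $O(\log(2d/\varepsilon))$ bits of precision. It uses $\mathrm{poly}(d,\log(1/\varepsilon))$ bit operations.

If $f$ is a $\lambda$-contraction with fixed point $x^*$, then $\|x-x^*\|\le\|f(x)-x\|/(1-\lambda)$. So $x^*$ can be approximated within distance $\varepsilon$ in time
$$\mathrm{poly}\Big(d,\ \log\frac1\varepsilon,\ \log\frac1{1-\lambda}\Big).$$

### Previous results

The best previous results for the $\ell_1$ norm are the following.

- **Iteration.** Banach iteration takes $O(\log(2d/\varepsilon)/(1-\lambda))$ steps, which is exponential in the bit length of $\lambda$.
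- **Fixed dimension.** Fearnley, Gordon, Mehta and Savani [2] gave an algorithm that is polynomial for fixed $d$. Chen, Li and Yannakakis [4] improved the time to $O(\log^{\lceil d/2\rceil}(1/\varepsilon))$ for fixed $d$.
- **Queries.** Chen, Li and Yannakakis [3] proved a polynomial query bound for $\ell_\infty$ and asked about $\ell_1$. Haslebacher, Lill, Schnider and Weber [5] showed that $O(d^2(\log\frac1\varepsilon+\log\frac1{1-\lambda}))$ queries suffice for every $\ell_p$ norm. They left open how to find the query points efficiently.
- **A special case.** Haslebacher [6] reduced the reachability problem ARRIVAL to $\ell_1$-contraction. Fan and Kim [7] recently solved ARRIVAL in polynomial time. Their algorithm uses the fact that the ARRIVAL map is a sum of explicit, monotone, one-variable routing functions with periodic increments.

For other norms, polynomial time is classical for $\ell_2$ [8] and was recently obtained for even $p$ [9]. For $\ell_\infty$, a quasipolynomial algorithm [10] was followed by the polynomial algorithm reported in [11].

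**What is new.** To my knowledge, Theorem 1 is the first polynomial-time algorithm for general $\ell_1$-contractions. It assumes no monotonicity, separability, smoothness or explicit description of $f$.

### The idea

Ghosh [1] studies updates $z_i\leftarrow-\beta\sum_{j\ne i}z_j$, where an adversary chooses $\beta\in[0,1)$ at each step. He shows that $\max(\sum_j z_j^+,\sum_j z_j^-)$ never increases. This potential is half the $\ell_1$ norm of the vector $(-\sum_j z_j,\,z)$. His proof tracks positive and negative mass separately, one coordinate move at a time. It therefore needs no consistency between the coefficients of different moves.

We apply a similar accounting to the $2d$ signed coordinate moves of an arbitrary nonexpansive map. The moves may be measured at different points, with very different step lengths, and then averaged. The accounting still shows that a nonnegative combination of them cancels any small regularized residual (Lemma 3).

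The algorithm keeps a product distribution over possible locations of the fixed point. Each round has three parts.

1. Run a random walk on the grid of quantiles of this distribution. Steer it so that the average of $f(x)-x$ equals $\gamma$ times the walk's mean displacement, while $\gamma$ decreases geometrically.
2. Stop when the mean has moved a distance $k$ or $\gamma$ is negligible. This takes about $k$ steps, so the walk has spread by only about $\sqrt k$. (Both estimates omit powers of $\log(d/\varepsilon)$.) It follows that either a coordinate of the fixed point lies in a narrow window, or a weighted majority of its coordinates lie beyond the walk.
3. Reweight the distribution using this conclusion.

Several other ingredients have precedents. The "narrow window" alternative parallels the missing-period lemma of Fan and Kim [7]. The reweighting is the multiplicative weights method [12], used as in probabilistic bisection [13]. Following a regularization path goes back to Browder [14]. Keeping a measure sparse while preserving finitely many integrals is Carathéodory recombination [15].

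Besides Banach's theorem, the proof uses two standard facts.

- **Hoeffding's lemma** [16]. If $Y\in[-1,1]$ is random and $\theta\in\mathbb R$, then $\mathbb E e^{\theta Y}\le\exp(\theta\,\mathbb EY+\theta^2/2)$.
- **Basic solutions** [17]. If a rational system $Ay=c,\ y\ge0$ with $r$ equations is feasible, then a solution with at most $r$ nonzero entries can be found in polynomial time.

## 2. Parameters and discretization

Set
$$b=\lceil\log_2(8d/\varepsilon)\rceil,\qquad \eta=2^{-b},\qquad L=12b,\qquad \sigma=2^{-L}=\eta^{12},\qquad \omega=\sigma^2,$$
$$n=96d^2L^2,\qquad \rho=2nL,\qquad k=6d^2\rho .$$
The walk will take at most $n^2$ steps and will be concentrated in a window of radius $\rho$. Numbers will be rounded to multiples of $\omega$.

We have $b\ge3$ and
$$8d\eta\le\varepsilon\le 1,\qquad k+1\le\eta^{-9},\qquad n^2=8kL\le 1/\sigma. \tag{1}$$
For the second inequality, note that $k=1152d^4L^3\le486\,b^3\eta^{-4}$, that $b^3\le\eta^{-2}$, and that $487\le\eta^{-3}$. The third then follows from $8L=96b\le\eta^{-3}$.

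Let $G=\{0,\eta^3,2\eta^3,\dots,1\}$. All queries lie in $G^d$ and have accuracy $\sigma/8$. We store the answers, so each queried point $x$ has a single answer $\tilde f(x)$. For the analysis, put $\tilde f(x)=f(x)$ at points that are never queried. Define
$$v(x)=(1-\eta)\tilde f(x)-x .$$
Call $x$ *good* if $\|v(x)\|\le3\eta$. **As soon as the algorithm queries a good point, it returns that point and halts.**

**Lemma 2.** There is a point $z\in G^d$, depending only on $f$ and $\eta$, such that the following hold for all $x,y\in G^d$.

- (a) $\|v(x)\|\le2d$.
- (b) $\|(x+v(x))-(y+v(y))\|\le\|x-y\|+\sigma/4$.
- (c) If $x$ is good, then $\|f(x)-x\|\le\varepsilon$.
- (d) If $x$ is not good and $s\in\{-1,1\}^d$ satisfies $s\cdot(z-x)=\|z-x\|$, then $s\cdot v(x)\ge\eta^2/2$.

*Proof.* The map $F=(1-\eta)f$ is a $(1-\eta)$-contraction of the cube, and $\|x+v(x)-F(x)\|\le\sigma/8$. This gives (a) and (b). If $x$ is good, then $\|f(x)-x\|\le3\eta+\sigma/8+d\eta\le\varepsilon$, which is (c).

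Let $z^*$ be the fixed point of $F$. Choose $z\in G^d$ with $\|z-z^*\|\le d\eta^3\le\eta^2/8$. If $x$ is not good, then
$$2\eta<\|F(x)-x\|\le2\|x-z^*\|.$$
Hence $\|F(x)-z^*\|\le(1-\eta)\|x-z^*\|\le\|x-z^*\|-\eta^2$. Replacing $z^*$ by $z$ and $F(x)$ by $x+v(x)$ gives
$$\|x+v(x)-z\|\le\|x-z\|-\eta^2+\eta^2/4+\sigma/8\le\|x-z\|-\eta^2/2 .$$
Therefore
$$s\cdot v(x)=s\cdot(z-x)-s\cdot(z-x-v(x))\ge\|z-x\|-\|z-x-v(x)\|\ge\eta^2/2.\qquad\square$$

The point $z$ is unknown to the algorithm and is fixed for the rest of the proof.

### Quantile coordinates

A round starts with probability distributions $p_1,\dots,p_d$ on $G$. For real $u$, define
$$q_i(u)=\min\Big\{y\in G:\ p_i([0,y])\ge\tfrac12+\tfrac{u}{4k}\Big\},$$
with $q_i(u)=1$ if this set is empty. Each $q_i$ is nondecreasing. For $|u|\le2k$,
$$p_i\{y<q_i(u)\}\ \le\ \tfrac12+\tfrac u{4k}\ \le\ p_i\{y\le q_i(u)\}. \tag{2}$$
For $u\in\mathbb Z^d$, put
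$$q(u)=(q_1(u_1),\dots,q_d(u_d)),\qquad V(u)=v(q(u)).$$
One evaluation of $V$ costs at most one query.

A *measure* will mean a finitely supported nonnegative function $\mu$ on $\mathbb Z^d$ with total mass at most $1$. We write $\mu[h]=\sum_u\mu(u)h(u)$, and use the same notation for the $p_i$.

## 3. The steering lemma

Let $D=\{\pm e_1,\dots,\pm e_d\}$ be the set of signed unit vectors. For a measure $\mu$ and $a\in D$, let
$$c_a=\sum_u\mu(u)\big(V(u+a)-V(u)\big).$$
This is the change in $\mu[V]$ when $\mu$ is shifted by $a$.

**Lemma 3.** Let $\gamma\ge\sigma/2$, and let $R\in\mathbb R^d$ satisfy $\|R\|\le\gamma/2$. Then there are numbers $\alpha_a\ge0$, for $a\in D$, such that
$$\sum_{a\in D}\alpha_a\le1\qquad\text{and}\qquad\sum_{a\in D}\alpha_a(\gamma a-c_a)=R .$$
They are obtained by solving one nonsingular $2d\times2d$ linear system.

*Proof.* Each $q_i$ is nondecreasing, so $q(u+a)-q(u)=h_a(u)\,a$ for some scalar $h_a(u)\ge0$. By Lemma 2(b),
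$$\|V(u+a)-V(u)+h_a(u)a\|\le h_a(u)+\sigma/4 .$$
Put $H_a=\mu[h_a]$ and $B_a=c_a+H_aa$. Summing the last inequality against $\mu$ gives
$$\|B_a\|\le H_a+\gamma/2. \tag{3}$$

Now separate positive and negative parts. For $y\in\mathbb R^d$, define $\widehat y\in\mathbb R_{\ge0}^D$ by $\widehat y_a=\max(a\cdot y,0)$. Then
$$\sum_a\widehat y_a\,a=y,\qquad\sum_a\widehat y_a=\|y\|.$$
Let $P$ be the $D\times D$ matrix whose column $a$ is $\widehat{B_a}/(H_a+\gamma)$. It is nonnegative, and by (3) its column sums are less than $1$. So $(I-P)^{-1}=\sum_{j\ge0}P^j$ exists and is nonnegative. Define
$$\pi=(I-P)^{-1}\widehat R,\qquad \alpha_a=\frac{\pi_a}{H_a+\gamma}\ge0 .$$

Adding up the coordinates of the equation $\pi-P\pi=\widehat R$ gives
$$\sum_a\alpha_a\big(H_a+\gamma-\|B_a\|\big)=\|R\|\le\gamma/2 .$$
Each bracket is at least $\gamma/2$ by (3), so $\sum_a\alpha_a\le1$.

Applying the linear map $y\mapsto\sum_a y_a\,a$ to the same equation gives
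$$\sum_a\alpha_a\big((H_a+\gamma)a-B_a\big)=R.$$
Since $(H_a+\gamma)a-B_a=\gamma a-c_a$, this is the required identity. $\square$

The bound $\sum_a\alpha_a\le1$ does not depend on the step lengths $h_a(u)$. This is what allows us to work on an arbitrarily distorted grid.

## 4. The walk

For $a\in D$, $u\in\mathbb Z^d$ and $t\ge1$, define
$$W_a(u)=\Big(1+\frac1n\Big)^{a\cdot u},\qquad \gamma_t=4d\Big(1+\frac1{4k}\Big)^{-(t-1)} .$$

**Procedure WALK.** Let $\mu_0$ be the unit mass at $0\in\mathbb Z^d$, and let $m_0=0\in\mathbb R^d$. For $t=1,2,\dots$ do the following.

1. **Steer.** Evaluate $V(u)$ and $V(u+a)$ for all $u\in\operatorname{supp}\mu_{t-1}$ and $a\in D$. Apply Lemma 3 with $\mu=\mu_{t-1}$, $\gamma=\gamma_t$ and $R=\mu_{t-1}[V]-\gamma_tm_{t-1}$. Round each $\alpha_a$ down to a multiple of $\omega$.
2. **Move.** Using the rounded values, set
$$\mu'(u)=\Big(1-\sum_a\alpha_a\Big)\mu_{t-1}(u)+\sum_a\alpha_a\,\mu_{t-1}(u-a),\qquad m_t=m_{t-1}+\sum_a\alpha_a\,a .$$
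3. **Sparsify.** Find a measure $\mu''$ supported on at most $3d+1$ points of $\operatorname{supp}\mu'$ that has the same integrals as $\mu'$ of the functions $1$, $V_1,\dots,V_d$ and $W_a$ for $a\in D$. This is a basic solution of $3d+1$ linear equations.
4. **Round.** Round every weight of $\mu''$ down to a multiple of $\omega$. Call the result $\mu_t$.
5. **Test.** If $\|m_t\|\ge k$ or $\gamma_t\le\sigma$, return $(\mu,m,\gamma)=(\mu_t,m_t,\gamma_t)$.

**Lemma 4.** WALK is well defined and takes at most $n^2$ steps. Unless it is interrupted by a good query, its output has the following properties.

- (i) $\|m\|\le k+1$, and either $\|m\|\ge k$ or $\gamma\le\sigma$.
- (ii) $\|\mu[V]-\gamma m\|\le\sigma/8$.
- (iii) The mass of $\mu$ is at least $3/4$, and $q(u)$ is not good for any $u\in\operatorname{supp}\mu$.
- (iv) $\mu\{u:\|u-m\|_\infty>\rho\}\le4d\sigma$.

*Proof.* **Number of steps.** We have $\gamma_1\le2^{L-1}$, and $\gamma_t$ at least halves every $4k$ steps. So the procedure stops by step $1+4k(2L-1)\le8kL=n^2$. Every executed step has $\gamma_t>\sigma/2$, because either $t=1$ or $\gamma_{t-1}>\sigma$.

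**Properties (i) and (ii).** We show by induction that Lemma 3 applies at step $t$ and that afterwards
$$\|\mu_t[V]-\gamma_tm_t\|\le\sigma/8. \tag{4}$$
For $t=1$, we have $\|R\|=\|V(0)\|\le2d=\gamma_1/2$. For $t>1$, we have $\|m_{t-1}\|<k$ and $\gamma_{t-1}-\gamma_t=\gamma_t/(4k)$. So (4) at step $t-1$ gives
$$\|R\|\le\sigma/8+(\gamma_{t-1}-\gamma_t)k=\sigma/8+\gamma_t/4\le\gamma_t/2 .$$
Thus Lemma 3 applies. After the move,
$$\mu'[V]-\gamma_tm_t=R-\sum_a\alpha_a(\gamma_ta-c_a).$$
The right side is zero for the unrounded $\alpha$. Since $\|\gamma_ta-c_a\|\le4d+4d$, its norm for the rounded $\alpha$ is at most $2d\cdot\omega\cdot8d=16d^2\omega$.

Sparsification preserves the integral of $V$. Rounding the weights changes that integral by at most $(3d+1)\omega\cdot2d\le8d^2\omega$. By (1), $24d^2\omega\le\sigma/8$. This proves (4), and hence (ii).

Property (i) follows from $\|m_t-m_{t-1}\|\le1$ and the stopping rule.

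**Property (iii).** Mass is lost only in rounding, at most $4d\omega$ per step. The total loss is at most $4d\omega n^2\le4d\sigma\le1/4$. For every $u\in\operatorname{supp}\mu_t$, the point $q(u)$ was queried in part 1 of step $t$, so it is not good.

**Property (iv).** Let $\theta=\ln(1+1/n)$, so that $\frac1{2n}\le\theta\le\frac1n$ and $W_a(u)=e^{\theta\,a\cdot u}$. At step $t$, let $\xi$ be the random vector that equals $a$ with probability $\alpha_a$ and equals $0$ otherwise. Then $\mathbb E\xi=m_t-m_{t-1}$. For each $a\in D$, Hoeffding's lemma gives
$$\mu_t[W_a]\le\mu'[W_a]=\mu_{t-1}[W_a]\;\mathbb Ee^{\theta\,a\cdot\xi}\le\mu_{t-1}[W_a]\,\exp\!\big(\theta\,a\cdot(m_t-m_{t-1})+\theta^2/2\big).$$
Initially $\mu_0[W_a]=1$, and there are at most $n^2$ steps. Hence $\mu[W_a]\le\exp(\theta\,a\cdot m+1/2)$. By Markov's inequality,
$$\mu\{u:a\cdot(u-m)>\rho\}\le e^{1/2-\theta\rho}\le e^{1/2-L}\le2\sigma .$$
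Summing over the $2d$ directions proves (iv). $\square$

## 5. What the walk reveals about the fixed point

Given the output $(\mu,m,\gamma)$ of WALK, define for each coordinate $i$
$$l_i=q_i(m_i-\rho),\qquad r_i=q_i(m_i+\rho),\qquad I_i=\{y\in G:l_i<y<r_i\},$$
$$O_i=\begin{cases}\{y\in G:y>l_i\}&\text{if }m_i\ge0,\\ \{y\in G:y<r_i\}&\text{if }m_i<0,\end{cases}
\qquad
w_i=\begin{cases}|m_i|/\|m\|&\text{if }\|m\|\ge k,\\ 0&\text{otherwise.}\end{cases}$$
The set $I_i$ is the interior of the window occupied by the walk. The set $O_i$ extends from the window in the direction the walk has travelled. Define the nonnegative score
$$g_i(y)=\mathbf 1[y\in I_i]+w_i\,\mathbf 1[y\in O_i].$$

**Lemma 5.** The scores satisfy
$$\sum_i g_i(z_i)\ge\frac12\qquad\text{and}\qquad\sum_i p_i[g_i]\le\frac12-\frac1{8d}.$$

*Proof.* **First inequality.** It is immediate if $z_i\in I_i$ for some $i$. So assume that $z_i\notin I_i$ for all $i$. Define $s\in\{-1,1\}^d$ as follows.

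- Suppose $m_i\ge0$. If $z_i\in O_i$, then $z_i\ge r_i$, and we put $s_i=1$. Otherwise $z_i\le l_i$, and we put $s_i=-1$.
- Suppose $m_i<0$. If $z_i\in O_i$, then $z_i\le l_i$, and we put $s_i=-1$. Otherwise $z_i\ge r_i$, and we put $s_i=1$.

By construction,
$$s\cdot m=\sum_i|m_i|\,\big(2\cdot\mathbf 1[z_i\in O_i]-1\big). \tag{5}$$
Moreover, $s\cdot(z-x)=\|z-x\|$ for every $x$ in the box $\prod_i[l_i,r_i]$.

Let $u\in\operatorname{supp}\mu$. If $\|u-m\|_\infty\le\rho$, then $q(u)$ lies in this box and is not good. Lemma 2(d) then gives $s\cdot V(u)\ge\eta^2/2$. For all other $u$, Lemma 2(a) gives $s\cdot V(u)\ge-2d$. By Lemma 4(iii), Lemma 4(iv) and (1),
$$s\cdot\mu[V]\ \ge\ \frac{\eta^2}2\Big(\frac34-4d\sigma\Big)-8d^2\sigma\ \ge\ \frac{3\eta^2}8-12d^2\sigma\ \ge\ \frac{\eta^2}4 .$$
Lemma 4(ii) now yields
$$\gamma\,(s\cdot m)\ge\eta^2/4-\sigma/8>\eta^3. \tag{6}$$
If $\gamma\le\sigma$, the left side of (6) would be at most $\sigma(k+1)\le\eta^3$. Hence $\gamma>\sigma$, and Lemma 4(i) gives $\|m\|\ge k$. Also $s\cdot m>0$ by (6). Dividing (5) by $\|m\|$ gives $\sum_iw_i\mathbf 1[z_i\in O_i]>1/2$, as required.

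**Second inequality.** We have $|m_i|+\rho\le k+1+\rho\le2k$, so (2) applies at $m_i\pm\rho$. It gives
$$p_i(I_i)\le\frac\rho{2k}=\frac1{12d^2},\qquad p_i(O_i)\le\frac12-\frac{|m_i|-\rho}{4k}.$$
(If $l_i=r_i$, then $I_i$ is empty and the first bound is trivial.)

If $\|m\|<k$, then $w=0$, and $\sum_ip_i[g_i]\le\frac1{12d}\le\frac12-\frac1{8d}$.

If $\|m\|\ge k$, then $\sum_iw_i=1$. By the Cauchy–Schwarz inequality,
$$\sum_iw_i|m_i|=\frac{\sum_im_i^2}{\|m\|}\ge\frac{\|m\|}d\ge\frac kd .$$
Therefore
$$\sum_ip_i[g_i]\le\frac1{12d}+\frac12-\frac1{4d}+\frac1{24d^2}\le\frac12-\frac1{8d}.\qquad\square$$

## 6. Proof of Theorem 1

**The algorithm.** Start with each $p_i$ uniform on $G$. Repeat the following round until a good point is queried.

1. Run WALK in the quantile coordinates of $p_1,\dots,p_d$.
2. Form the scores $g_i$ of Section 5.
3. With $\beta=1/(2d)$, replace each $p_i$ by
$$p_i'(y)=p_i(y)\,\frac{1+\beta g_i(y)}{1+\beta\,p_i[g_i]} .$$

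By Lemma 2(c), any point returned is a valid answer.

**Number of rounds.** Let $\Phi=\prod_ip_i(z_i)$. Initially $\Phi=|G|^{-d}$, and always $\Phi\le1$. In a completed round, Lemma 5 gives
$$\prod_i\big(1+\beta g_i(z_i)\big)\ge1+\frac\beta2\ge\exp\Big(\frac\beta2-\frac{\beta^2}8\Big)$$
and
$$\prod_i\big(1+\beta p_i[g_i]\big)\le\exp\Big(\frac\beta2-\frac\beta{8d}\Big).$$
So each completed round increases $\ln\Phi$ by at least
$$\frac\beta{8d}-\frac{\beta^2}8=\frac1{32d^2}.$$
At most $32d^3\ln|G|=O(d^3b)$ rounds can therefore be completed. Since WALK always terminates, the algorithm queries a good point within $O(d^3b)$ rounds.

**Number of queries.** A round has at most $n^2=O(d^4b^4)$ steps. A step makes at most $(3d+1)(2d+1)$ queries. The total is $O(d^9b^5)$. The coordinates of each query point, and the accuracy $\sigma/8$, have $O(b)$ bits.

**Bit complexity of WALK.** At the end of each step, the weights of $\mu_t$ and the coordinates of $m_t$ are multiples of $\omega$ of absolute value at most $k+1$. So they have $O(b)$ bits. Every support point satisfies $\|u\|\le n^2$. Hence $W_a(u)$ and $\gamma_t$ are rationals with $O(n^2\log k)$ bits.

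Each step therefore solves one linear system and finds one basic solution, both on inputs of polynomial bit length. Rounding prevents the lengths from growing between steps. The irrational number $\theta$ appears only in the analysis.

**Bit complexity of the distributions.** The grid $G$ is never listed. Each $g_i$ is constant on each of at most three intervals that partition $G$, and its values are rationals with $O(b)$ bits. After $j$ rounds, $p_i$ is thus constant on each of at most $2j+1$ intervals.

On each interval we store the unnormalized weight, which is a product of $j$ factors $1+\beta g_i$ and has $O(jb)$ bits. Cumulative probabilities can then be computed exactly in polynomial time. Each quantile is found by binary search over $G$ with $O(b)$ such computations.

The total number of bit operations is polynomial in $d$ and $b$. $\blacksquare$

## 7. Consequences

The $\ell_1$ distance is additive along a path that changes each coordinate once. So, on a cube, an $\ell_1$ Lipschitz bound need only be checked on pairs of points that differ in one coordinate. This makes Theorem 1 easy to apply. In both corollaries, the given functions are accessed through approximation oracles.

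### Nonlinear diagonally dominant systems

Let $\Pi$ denote coordinatewise projection onto $[0,1]^d$. The variational inequality on the cube for a map $H$ is the equation $x=\Pi(x-H(x))$. At interior points it says $H(x)=0$. If $H_i$ is the marginal cost of player $i$ in a game whose costs are convex in each player's own action, its solutions are the Nash equilibria.

**Corollary 6.** Let $\Lambda\ge1$ be an integer, and let $H:[0,1]^d\to\mathbb R^d$ satisfy
$$\sum_{i\ne j}|H_i(x+te_j)-H_i(x)|\ \le\ H_j(x+te_j)-H_j(x)\ \le\ \Lambda t$$
whenever $t>0$ and both points lie in the cube. Then a point $x$ with $\|x-\Pi(x-H(x))\|\le\varepsilon$ can be found in time $\mathrm{poly}(d,\log(\Lambda/\varepsilon))$.

*Proof.* Raise $x_j$ by $t$, and let $\Delta\in[0,\Lambda t]$ be the resulting increase in $H_j$. Coordinate $j$ of $x-H(x)/\Lambda$ increases by $t-\Delta/\Lambda\ge0$. The other coordinates change by at most $\Delta/\Lambda$ in total. Since $\Pi$ is nonexpansive, so is $f(x)=\Pi(x-H(x)/\Lambda)$.

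Apply Theorem 1 to $f$ with accuracy $\varepsilon/\Lambda$. As a function of $\tau\ge0$, the absolute value of coordinate $i$ of $x-\Pi(x-\tau H(x))$ has the form $\min(\tau|H_i(x)|,C_i)$ with $C_i\ge0$. Its value at $\tau=1$ is therefore at most $\Lambda$ times its value at $\tau=1/\Lambda$. $\square$

The corollary requires no strict dominance, symmetry or sign pattern.

### Financial clearing with arbitrary monotone payment rules

There are $d$ banks. Bank $i$ has integer external assets $A_i\ge0$ and integer total debt $T_i\ge0$. When it holds an amount $y$, it pays $P_{ij}(y)\ge0$ to bank $j$. Each $P_{ij}$ is nondecreasing, and $\sum_jP_{ij}(y)=\min(y,T_i)$. A *clearing state* is a fixed point of
$$f_j(x)=A_j+\sum_iP_{ij}(x_i).$$
Explicit piecewise-linear payment rules are treated in [18]. Here the rules are arbitrary.

**Corollary 7.** Let $M=1+\sum_i(A_i+T_i)$. A state $x$ with $\|f(x)-x\|\le\varepsilon$ can be found in time $\mathrm{poly}(d,\log(M/\varepsilon))$.

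*Proof.* The map $f$ sends $[0,M]^d$ into itself. Raising $x_i$ by $t$ adds to $f(x)$ a nonnegative vector whose entries sum to at most $t$. So $f$ is nonexpansive. Rescale to the unit cube and apply Theorem 1 with accuracy $\varepsilon/M$. $\square$

Together with Haslebacher's reduction [6], Theorem 1 also gives another proof of the theorem of Fan and Kim [7] that ARRIVAL is in P.

### Scope

Nonexpansiveness is a promise: if it fails, the algorithm need not exhibit a violating pair of points. The exponents have not been optimized, and the number of queries is larger than in [5]. Lemma 3 is specific to $\ell_1$, so the argument makes no claim about other $\ell_p$ norms.
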